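\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\Y}{\mathcal Y}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\Cost}{\mathcal C}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm d}
\newcommand{\zc}{z_{\mathrm c}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sinc}{sinc}
\newcommand{\proofstep}[1]{\par\medskip\noindent\emph{#1.}\ }

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Exactness of Onsager's theory for thin hard rods}
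\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider hard spherocylinders of unit length and diameter $\eps$ in three
dimensions, with continuous positions and orientations, at activity $z/\eps$.
For every $z$, we prove that Onsager's second-virial functional gives the free
energy as $\eps\to0$, with an error $O(\eps^{1/3})$ that is uniform in the
volume, and that it governs the large deviations of the empirical measure.
The limiting pressure therefore has a first-order isotropic--nematic
transition, above which the rods are orientationally ordered over distances
much larger than their length. The proof reveals the rods in random order and
replaces their empirical measure by an average of conditional intensities.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

The object of this paper is the gas of hard spherocylinders, with
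grand-canonical partition function
\begin{equation}
\label{eq:Z}
Z_\eps(z)=\sum_{n\geq0}\frac1{n!}\Bigl(\frac z\eps\Bigr)^{n}
\int_{\Y^n}\prod_{i<j}\bigl(1-h(y_i,y_j)\bigr)\dd y_1\cdots\dd y_n .
\end{equation}
Here $\Y=\T\times\Sph$, where $\T=(\R/L\mathbb Z)^3$, and
$\dd y=\dd x\dd\omega$ with $\dd\omega$ the uniform probability on the sphere.
A point $y=(x,\omega)$ stands for the rod formed by the points within distance
$\eps/2$ of the segment $x+[-\frac12,\frac12]\omega$. The function $h$ equals
$1$ when two rods overlap and $0$ otherwise. Onsager \cite{Onsager} proposed
this model in 1949 to explain why dilute suspensions of elongated colloids
separate into an isotropic phase and an aligned, or \emph{nematic}, phase. It
has since served as the basic example of order produced by entropy alone.

Two rods exclude each other from a volume
$2\eps|\omega\times\omega'|+O(\eps^2)$, so the relevant number density is of
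order $1/\eps$. Onsager estimated that at such densities the third virial term
is smaller than the second by a factor of order $\eps\log(1/\eps)$. He discarded
it, along with all later terms. For a density $f(\omega)/\eps$, what remains is
the functional
\begin{equation}
\label{eq:G}
\G_z(f)=\int_{\Sph}\Bigl(f\log\frac fz-f\Bigr)\dd\omega
+\iint_{\Sph\times\Sph}|\omega\times\omega'|\,f(\omega)f(\omega')
\dd\omega\dd\omega' ,
\end{equation}
and the prediction is that, for all $z>0$,
\begin{equation}
\label{eq:claim}
\lim_{\eps\to0}\,\lim_{L\to\infty}\frac{\eps}{L^3}\log Z_\eps(z)
=p(z):=-\min_{f\geq0}\G_z(f).
\end{equation}
Physicists regard \eqref{eq:claim} as exact \cite{VL}, and computations of
virial coefficients support it \cite{Frenkel}. The functional itself is well
studied: Kayser and Ravech\'e \cite{KR} and Vollmer \cite{Vollmer} analyzed the
bifurcation of its anisotropic critical points. To our knowledge, however,
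\eqref{eq:claim} has not been proved at any activity where the minimizer is
anisotropic.

One line of work makes the expansion rigorous. Jansen, Kuna and Tsagkarogiannis
\cite{JKT} obtain a convergent density functional for rods with continuous
orientations at small density; see also \cite{PVZ} for a reexamination of
Onsager's derivation. An expansion around $z=0$ cannot cross a phase
transition, however small its individual terms are.

A second line restricts the rods to finitely many directions. Nematic order is
then accessible through contour methods, as shown by Disertori and Giuliani
\cite{DG} for lattice rods and by Disertori, Giuliani and Jauslin \cite{DGJ} for
plates. These are different models, not described by \eqref{eq:G}.

The closest analogue of \eqref{eq:claim} is the theorem of Lebowitz and Penrose
\cite{LP}, which derives the van der Waals--Maxwell theory from a weak potential
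of long range. Their proof uses that such a potential is almost constant on
cells containing many particles. For rods this fails completely. The
interaction is either zero or infinite, and the interaction term of
\eqref{eq:G} does not approximate any microscopic energy.

Here we prove \eqref{eq:claim} for every $z$. Our starting point is the
\emph{conditional approximation} of S.~Wang \cite{Wang}, which has a forerunner
in the weak convergence method of Dupuis and Ellis \cite{DE}. Given the law of
$N$ particles, Wang considers the conditional law $\nu_k$ of the $k$th particle
given the earlier ones. The average of the $\nu_k$ differs from the empirical
measure by a martingale. Unlike the empirical measure, it has finite entropy by
the chain rule, so a mean-field inequality can be applied to it. We use the
same device in continuous time. Each rod receives an independent uniform birth
time in $[0,1]$, and we set
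\[
\bar\lambda=\int_0^1\lambda_t\dd t,
\]
where $\lambda_t/\eps$ is the intensity of births conditionally on the rods born
before $t$.

In \cite{Wang} the interaction energy is evaluated on the empirical measure and
then transferred to the conditional laws. Hard rods have no energy to transfer,
and we have to extract the interaction from the conditional entropies. The
intensity $\lambda_t$ vanishes on the positions already blocked at time $t$,
which makes its entropy large. To measure this effect, let $\chi_t(y)$ indicate
that $y$ is still vacant, and let $W$ be the operator with kernel $h/\eps$. Then
\[
M_t=\chi_t\exp\Bigl(\int_0^tW\lambda_s\dd s\Bigr)
\]
is a martingale at each $y$. Two thin rods are rarely blocked by the same third
rod, so the local averages of $M_t$ stay close to $1$. The extra entropy at time
$t$ is therefore $\langle\lambda_t,\int_0^tW\lambda_s\dd s\rangle$ to leading
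order. Its time integral is $\frac12\langle\bar\lambda,W\bar\lambda\rangle$,
which is Onsager's term.

Several ingredients are borrowed. Revealing a configuration in random order is a
standard form of the entropy method \cite{Radhakrishnan}, and Kozma and Samotij
\cite{KS} used conditional laws to prove mean-field bounds for lower tails. Our
formula for the partition function is of the type established in \cite{BDM}. The
trial process used for the opposite bound is a variant of the random greedy
algorithm \cite{BB}.

Our estimates are uniform in $L$, so the thermodynamic limit may be taken first.
As in \cite{LP}, the sharp transition appears in the subsequent limit
$\eps\to0$. We prove neither a singularity of the pressure nor infinite-range
order at fixed $\eps$.

\subsubsection*{Organization of paper}

Section~\ref{sec:mr} states three results:
\begin{itemize}
\item[(i)] convergence of the free energy, for arbitrary activity profiles;
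\item[(ii)] a large deviation principle for the empirical measure;
\item[(iii)] orientational order on scales larger than the rod length.
\end{itemize}
Section~\ref{sec:exm} applies them to the isotropic--nematic transition and to
confined rods. Section~\ref{sec:approx} sets up the conditional approximation,
and Section~\ref{sec:coercivity} derives from it the main lower bound. Results
(i) and (ii) are proved in Section~\ref{sec:free-energy}, and (iii) in
Section~\ref{sec:order}. Appendix~\ref{app:kernel} estimates the operator $W$,
and Appendix~\ref{app:onsager} treats the variational problem for $\G_z$.

\section{Main results}
\label{sec:mr}

\subsection{Setting and functionals}

Throughout, $0<\eps\leq1$ and $L\geq8$. We allow the activity to be any
measurable function $\zeta\colon\Y\to[0,z]$, and write $Z_\eps(\zeta)$ for
\eqref{eq:Z} with $z^n$ replaced by $\prod_i\zeta(y_i)$. The \emph{Gibbs
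measure} is the law of the configuration $\eta=\{y_1,\dots,y_n\}$ obtained by
normalizing this sum. The empirical measure is
\[
\mu=\eps\sum_{y\in\eta}\delta_y .
\]
Brackets denote integration over $\Y$, and $\|\cdot\|$ is the norm of $L^2(\Y)$
or the associated operator norm. For finite measures on $\Y$ or on $\Sph$ we use
the distance
\[
d(\nu,\nu')=\sup\Bigl\{\int\phi\dd(\nu-\nu'):
|\phi|\leq1,\ \mathrm{Lip}\,\phi\leq1\Bigr\},
\]
which metrizes weak convergence. Densities are identified with measures.

\begin{defn*}
For a function $u$ on $\Y$, set
\[
Tu(x,\omega)=\int_{-1/2}^{1/2}u(x+s\omega,\omega)\dd s,\qquad
Bu(x,\omega)=2\int_{\Sph}|\omega\times\omega'|\,u(x,\omega')\dd\omega' ,
\]
and $W_0=TBT$. The \emph{Onsager functional} of $u\geq0$ is
\[
\F_\zeta(u)=\int_\Y\Bigl(u\log\frac u\zeta-u\Bigr)\dd y
+\frac12\langle u,W_0u\rangle .
\]
It is $+\infty$ on measures that are not absolutely continuous with respect to
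$\zeta\dd y$.
\end{defn*}

Thus $Tu$ is the density of rod material at a point, and $B$ is the interaction
in \eqref{eq:G}. Since $W_0$ preserves positivity,
\begin{equation}
\label{eq:truncation}
\F_\zeta\bigl(\min(u,A\zeta)\bigr)\leq\F_\zeta(u)\qquad\text{for all $A\geq1$.}
\end{equation}
We write $\M_z$ for the set of minimizers of $\G_z$. By
Appendix~\ref{app:onsager}, it is a nonempty compact subset of $C(\Sph)$, and its
elements solve
\begin{equation}
\label{eq:EL}
f=ze^{-Bf}.
\end{equation}

\subsection{Free energy}

\begin{thm}
\label{thm:free-energy}
For every $z>0$ there is a constant $C$, depending only on $z$, such that for all
$\eps\in(0,1]$, all $L\geq8$ and all measurable $\zeta\colon\Y\to[0,z]$,
\[
\bigl|\eps\log Z_\eps(\zeta)+\inf\F_\zeta\bigr|\leq C\eps^{1/3}L^3 .
\]
\end{thm}

For constant activity the infimum is attained by spatially homogeneous
densities, which gives \eqref{eq:claim}.

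\begin{cor}
\label{cor:pressure}
With the constant of Theorem~\ref{thm:free-energy}, for all $z'\in(0,z]$,
\[
\Bigl|\frac\eps{L^3}\log Z_\eps(z')-p(z')\Bigr|\leq C\eps^{1/3}.
\]
\end{cor}

\subsection{Large deviations}

Theorem~\ref{thm:free-energy} involves only the infimum of $\F_\zeta$, which is
not convex in general. The next result identifies the whole functional,
including its metastable critical points.

\begin{thm}
\label{thm:ldp}
Fix $L\geq8$ and a bounded measurable $\zeta\geq0$. Under the Gibbs measure, $\mu$
satisfies a large deviation principle in the weak topology as $\eps\to0$, with
speed $1/\eps$ and good rate function $\F_\zeta-\inf\F_\zeta$.
\end{thm}

\subsection{Orientational order}

Let $D_R(x)\subset\T$ be the ball of radius $R$ centered at $x$. The local
distribution of orientations is the measure on $\Sph$ given by
\[
\mu_{x,R}=\frac{\eps}{|D_R|}
\sum_{(x',\omega)\in\eta,\ x'\in D_R(x)}\delta_\omega .
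\]

\begin{thm}
\label{thm:order}
Fix a constant activity $z>0$. Let $L\geq8$ and $R\in[1,L/4]$ depend on $\eps$ in
any way such that $R\,\eps^{1/6}\to0$. Then, under the Gibbs measure,
\[
\lim_{\eps\to0}\E\bigl[\dist(\mu_{0,R},\M_z)\bigr]=0,
\]
where the distance is taken with respect to $d$.
\end{thm}

\begin{rem}
The set $\M_z$ is invariant under rotations but is not convex. The theorem says
that the rods in a ball follow a \emph{single} minimizer, rather than a mixture
of rotated ones, even when the radius is much larger than the rod length.
\end{rem}

\subsection{Future directions}

\subsubsection*{Optimal rate}
The exponent $1/3$ comes from balancing two errors in a coarse-graining. The
third virial coefficient suggests that the true error in
Corollary~\ref{cor:pressure} is of order $\eps\log(1/\eps)$.

\subsubsection*{Fixed aspect ratio}
One expects a density jump and long-range order at every small fixed $\eps$. The
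latter would break a continuous symmetry, and its proof would have to control the
director at scales far beyond those of Theorem~\ref{thm:order}.

\section{Examples}
\label{sec:exm}

\subsection{The isotropic--nematic transition}

Let $\rho_z$ be the constant solution of \eqref{eq:EL}, that is,
$\rho_ze^{\pi\rho_z/2}=z$. For a nonzero measure $\nu$ on $\Sph$, consider the
mean sine of the angle between two rods,
\[
S(\nu)=\nu(\Sph)^{-2}\iint|\omega\times\omega'|\,\nu(\dd\omega)\,\nu(\dd\omega').
\]
It equals $\pi/4$ for isotropic $\nu$ and $0$ for parallel rods. The following
description of $\M_z$ rests on the classical stability analysis of
\cite{KR,Vollmer}. A complete proof is included in Appendix~\ref{app:onsager}.

\begin{prop}
\label{prop:phase}
There exists $\zc\in[16/\pi,16e^8/\pi)$ with the following properties.
\begin{itemize}
\item[(a)] If $z<\zc$, then $\M_z=\{\rho_z\}$.
\item[(b)] If $z>\zc$, then $S_z:=\max_{\M_z}S<\pi/4$. Moreover $S_z\to0$ as
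$z\to\infty$.
\item[(c)] The left and right derivatives $\rho_{\mathrm I}$ and
$\rho_{\mathrm N}$ of $s\mapsto p(e^s)$ at $s=\log\zc$ satisfy
$\rho_{\mathrm I}<\rho_{\mathrm N}$.
\end{itemize}
\end{prop}

Numerically, $\frac\pi4\rho_{\mathrm I}\approx3.29$ and
$\frac\pi4\rho_{\mathrm N}\approx4.19$ \cite{VL}. Let
$\varrho_\eps(z)=\eps L^{-3}\E|\eta|$ be the rescaled mean density of the gas.

\begin{cor}
\label{cor:transition}
There is an absolute constant $C$ such that for all $\eps\in(0,1]$, $L\geq8$ and
$t\in(0,1]$,
\[
\varrho_\eps(\zc e^{-t})\leq\rho_{\mathrm I}+\frac{C\eps^{1/3}}t,\qquad
\varrho_\eps(\zc e^{t})\geq\rho_{\mathrm N}-\frac{C\eps^{1/3}}t .
\]
In the setting of Theorem~\ref{thm:order}, $\mu_{0,R}\to\rho_z\dd\omega$ in
probability if $z<\zc$. If $z>\zc$, then for each $\kappa>0$ the probability that
$S(\mu_{0,R})\leq S_z+\kappa$ tends to one.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:transition}]
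The function $s\mapsto\eps L^{-3}\log Z_\eps(e^s)$ is convex with derivative
$\varrho_\eps(e^s)$. Compare this derivative at $\log\zc\pm t$ with the difference
quotient based at $\log\zc$, and apply Corollary~\ref{cor:pressure} and the
convexity of $s\mapsto p(e^s)$. The other claims follow from
Theorem~\ref{thm:order} and Proposition~\ref{prop:phase}, because $S$ is
continuous near the compact set $\M_z$.
\end{proof}

The density thus rises by a fixed amount across a window of activities of width
$O(\eps^{1/3})$, whatever the volume.

\subsection{Walls and external fields}

Theorem~\ref{thm:free-energy} requires no regularity of $\zeta$, which may also
depend on $\eps$. For a container $\Omega\subset\T$ and a potential $V\geq0$ on
$\Y$, one may take $\zeta(y)=ze^{-V(y)}$ when the rod $y$ lies in $\Omega$, and
$\zeta(y)=0$ otherwise. Hence $\F_\zeta$ also gives the leading-order free energy
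of rods near hard walls, or in an aligning field, including when these vary on the
scale of the rod length.

\section{Conditional approximation}
\label{sec:approx}

This section represents the Gibbs measure as a birth process and studies two
martingales attached to it.

Let $\mathsf P$ be the law of the Poisson process on $[0,1]\times\Y$ with intensity
$\eps^{-1}\zeta(y)\dd t\dd y$. Denote by $\eta_t$ the set of rods born up to time
$t$, and put
\[
\chi_t(y)=\prod_{y'\in\eta_t}\bigl(1-h(y,y')\bigr).
\]

\begin{defn*}
Let $A\geq1$. An \emph{$A$-growth} is a predictable field $\lambda_t(y)$ satisfying
$0\leq\lambda_t\leq A\zeta\chi_{t-}$.
\end{defn*}

By Girsanov's theorem for marked point processes \cite[Chapter~VIII]{Bremaud}, the
formula
\begin{equation}
\label{eq:girsanov}
\frac{\dd\mathsf Q}{\dd\mathsf P}
=\exp\Bigl(-\frac1\eps\int_0^1\!\!\int_\Y(\lambda_t-\zeta)\dd y\dd t\Bigr)
\prod_{\text{births }(t,y)}\frac{\lambda_t(y)}{\zeta(y)}
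\end{equation}
defines a probability under which rods are born with intensity $\lambda_t(y)/\eps$.
The configuration $\eta_1$ is then almost surely free of overlaps. When a growth is
given, $\E$ refers to $\mathsf Q$, the measure $\mu$ is the empirical measure of
$\eta_1$, and
\[
\bar\lambda=\int_0^1\lambda_t\dd t,\qquad
\Cost(\lambda)=\E\int_0^1\!\!\int_\Y
\Bigl(\lambda_t\log\frac{\lambda_t}\zeta-\lambda_t\Bigr)\dd y\dd t .
\]
From now on $C$ denotes constants depending only on $A$ and $z$. We do not
distinguish $\chi_t$ from $\chi_{t-}$ under time integrals.

The first lemma is the chain rule for entropy. Let $\Phi$ be a bounded function of
finite measures on $\Y$ that is $\kappa$-Lipschitz for $d$. Write
$Z_\eps(\zeta,\Phi)$ for the partition function with the extra weight
$e^{-\Phi(\mu)/\eps}$.

\begin{lem}
\label{lem:variational}
Every growth satisfies
\[
\Cost(\lambda)+\E[\Phi(\mu)]\geq-\eps\log Z_\eps(\zeta,\Phi).
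\]
Equality holds for some $e^\kappa$-growth. When $\Phi=0$, this is a $1$-growth under
which $\eta_1$ follows the Gibbs measure.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:variational}]
Let $G(\eta)$ equal $e^{-\Phi(\mu)/\eps}$ if $\eta$ has no overlap and $0$
otherwise. Let $\mathsf P^*$ be the probability proportional to
$G(\eta_1)\mathsf P$. We have
$Z_\eps(\zeta,\Phi)=e^{\langle1,\zeta\rangle/\eps}\,\E_{\mathsf P}[G(\eta_1)]$.
Taking the logarithm in \eqref{eq:girsanov} and then the expectation shows that the
relative entropy satisfies
$\eps H(\mathsf Q|\mathsf P)=\Cost(\lambda)+\langle1,\zeta\rangle$. Therefore
\[
\Cost(\lambda)+\E[\Phi(\mu)]+\eps\log Z_\eps(\zeta,\Phi)
=\eps H(\mathsf Q|\mathsf P^*)\geq0 .
\]

It remains to realize $\mathsf P^*$ by a growth. Set
$G_t(\eta)=\E_{\mathsf P}[G(\eta\cup(\eta_1\setminus\eta_t))]$, which is positive
when $\eta$ has no overlap, and
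\[
\lambda_t(y)=\zeta(y)\,\frac{G_t(\eta_{t-}\cup\{y\})}{G_t(\eta_{t-})},
\]
with $0/0=0$. Adding a rod never removes an overlap, and it moves $\mu$ by at most
$\eps$. Hence $\lambda$ is an $e^\kappa$-growth. As long as no overlap has occurred,
the backward Kolmogorov equation gives
$\partial_t\log G_t(\eta_t)=-\eps^{-1}\langle1,\lambda_t-\zeta\rangle$ between
births, while a birth at $(t,y)$ multiplies $G_t(\eta_t)$ by
$\lambda_t(y)/\zeta(y)$. So \eqref{eq:girsanov} equals $G(\eta_1)/G_0(\emptyset)$,
that is, $\mathsf Q=\mathsf P^*$.
\end{proof}

The second lemma is the counterpart of the martingale approximation in \cite{Wang}.
Write $\widetilde N(\dd t,\dd y)$ for the counting measure of births minus
$\eps^{-1}\lambda_t(y)\dd t\dd y$.

\begin{lem}
\label{lem:additive}
For every $A$-growth and every bounded function $\phi$ on $\Y$,
\[
\E\bigl[\langle\phi,\mu-\bar\lambda\rangle^2\bigr]\leq Az\,\eps\,\|\phi\|^2 .
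\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:additive}]
We have $\langle\phi,\mu-\bar\lambda\rangle=\eps\int\phi\dd\widetilde N$, whose
second moment is $\eps\,\E\langle\phi^2,\bar\lambda\rangle$.
\end{proof}

To handle the hard core we need a coarse-graining. Fix
\[
\delta=\eps^{1/3}.
\]
Divide $\T$ into equal cubes with side in $[\delta/2,\delta]$. Divide each face of
$[-1,1]^3$ into $\lceil1/\delta\rceil^2$ equal squares and project them radially
onto $\Sph$. A \emph{cell} is the product of a cube and a projected square. Let
$\Pi$ be the orthogonal projection of $L^2(\Y)$ that averages over each cell. Recall
that $W$ is the self-adjoint operator with kernel $h(y,y')/\eps$.

\begin{lem}
\label{lem:kernel}
We have $W1\leq13$, and hence $\|W\|\leq13$. The operator $W_0$ is bounded from
$L^2(\Y)$ to $H^1(\Y)$, uniformly in $L$. With absolute constants,
\[
\|W-W_0\|\leq C\eps,\qquad
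\|W-\Pi W_0\Pi\|+\|W_0-\Pi W_0\Pi\|+\|W(1-\Pi)\|\leq C\delta ,
\]
and every cell $K$ satisfies $\|W\one_K\|^2\leq C|K|^2/\delta$.
\end{lem}

This deterministic lemma is proved in Appendix~\ref{app:kernel}. Given a growth,
define
\[
\Lambda_t=\int_0^tW\lambda_s\dd s,\qquad M_t=\chi_te^{\Lambda_t}.
\]
Both are bounded by $C$, because $0\leq\Lambda_t\leq13Az$.

\begin{lem}
\label{lem:multiplicative}
For every $A$-growth, every $t\in[0,1]$ and every $y\in\Y$, we have $\E[M_t(y)]=1$.
If $g$ is a deterministic function with $0\leq g\leq Az$, then
\[
\E\bigl[\|\Pi\bigl(g(M_t-1)\bigr)\|^2\bigr]\leq C\delta^2L^3 .
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:multiplicative}]
Between births, $M_t(y)$ grows at the relative rate $W\lambda_t(y)$. It drops to
zero when a rod overlapping $y$ is born, which occurs at the same rate. Thus
\[
M_t(y)=1-\int_0^t\!\!\int_\Y M_{s-}(y)\,h(y,y')\,\widetilde N(\dd s,\dd y')
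\]
is a bounded martingale. Multiply by $g\one_K$, for a cell $K$, and integrate in
$y$. Since $h/\eps$ is the kernel of $W$, the isometry for compensated integrals
gives
\[
\E\bigl[\langle g\one_K,M_t-1\rangle^2\bigr]
=\E\int_0^t\!\!\int_\Y\bigl(\eps W(g\one_KM_s)\bigr)^2\,
\frac{\lambda_s}\eps\dd y'\dd s
\leq C\eps\,\|W\one_K\|^2\leq C\frac\eps\delta|K|^2 .
\]
Divide by $|K|$, sum over the cells, and use $\eps/\delta=\delta^2$.
\end{proof}

\section{Coercivity}
\label{sec:coercivity}

We now show that the entropy of any growth dominates the full Onsager functional of
its coarse-grained average.

\begin{prop}
\label{prop:coercivity}
Let $\lambda$ be an $A$-growth and let $u=\zeta\,\Pi\bar\lambda/\Pi\zeta$, with
$0/0=0$. Then $0\leq u\leq A\zeta$, $\Pi u=\Pi\bar\lambda$, and
\[
\Cost(\lambda)\geq\E[\F_\zeta(u)]-C\delta L^3 .
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:coercivity}]
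Put $\theta_t=\Pi\lambda_t/\Pi\zeta\in[0,A]$ and $u_t=\zeta\theta_t$. Then
$\theta_t$ is constant on cells, $\Pi u_t=\Pi\lambda_t$ and $u=\int_0^1u_t\dd t$.
This gives the first two claims.

\proofstep{Step 1: Conditional entropy}
At almost every point where $\lambda_t>0$, we have $\theta_t>0$ and
$M_t=e^{\Lambda_t}$. Apply $a\log(a/b)\geq a-b$ with $a=\lambda_t$ and $b=u_tM_t$ to
get
\[
\lambda_t\log\frac{\lambda_t}\zeta-\lambda_t
\geq\lambda_t\log\theta_t+\lambda_t\Lambda_t-u_tM_t .
\]
The same inequality is trivial where $\lambda_t=0$. Since $\theta_t$ is constant on
cells, $\langle\lambda_t,\log\theta_t\rangle=\langle u_t,\log\theta_t\rangle$ and
$\langle u_t,M_t-1\rangle=\langle\theta_t,\Pi(\zeta(M_t-1))\rangle$. By
Lemma~\ref{lem:multiplicative}, the expectation of the latter is at most
$C\delta L^3$. Hence
\[
\Cost(\lambda)\geq
\E\int_0^1\!\!\int_\Y\Bigl(u_t\log\frac{u_t}\zeta-u_t\Bigr)\dd y\dd t
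+\E\int_0^1\langle\lambda_t,\Lambda_t\rangle\dd t-C\delta L^3 .
\]

\proofstep{Step 2: Averaging in time}
By convexity, the first term on the right is at least
$\E\int_\Y(u\log(u/\zeta)-u)\dd y$. By the symmetry of $W$,
\[
\int_0^1\langle\lambda_t,\Lambda_t\rangle\dd t
=\iint_{0<s<t<1}\langle\lambda_t,W\lambda_s\rangle\dd s\dd t
=\frac12\langle\bar\lambda,W\bar\lambda\rangle .
\]
Finally $\Pi\bar\lambda=\Pi u$, so Lemma~\ref{lem:kernel} yields
\[
\bigl|\langle\bar\lambda,W\bar\lambda\rangle-\langle u,W_0u\rangle\bigr|
\leq C\delta\bigl(\|\bar\lambda\|^2+\|u\|^2\bigr)\leq C\delta L^3 .\qedhere
\]
\end{proof}

\section{Free energy and large deviations}
\label{sec:free-energy}

\subsection{A trial growth}

The matching bound comes from inserting rods at a rate that compensates for the
shrinking of the vacant set.

\begin{prop}
\label{prop:trial}
Let $u$ be a deterministic function with $0\leq u\leq A\zeta$. Then
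$\lambda_t=ue^{tWu}\chi_{t-}$ is an $Ae^{13Az}$-growth, and
\[
\Cost(\lambda)\leq\F_\zeta(u)+C\delta L^3,\qquad
\E\bigl[\|\Pi(\bar\lambda-u)\|^2\bigr]\leq C\delta^2L^3 .
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:trial}]
The first claim follows from $Wu\leq13Az$. Let $\Delta_t=\Lambda_t-tWu$, which is
bounded by $C$. Then $\lambda_t=uM_te^{-\Delta_t}$, so that
\begin{equation}
\label{eq:trial}
\lambda_t-u=u(M_t-1)+r_t,\qquad|r_t|\leq Cu|\Delta_t| .
\end{equation}
Write $W=W(1-\Pi)+W\Pi$. Lemmas~\ref{lem:kernel} and \ref{lem:multiplicative} give
\[
\E\bigl[\|W\bigl(u(M_t-1)\bigr)\|^2\bigr]\leq C\delta^2L^3 .
\]
Since $\Delta_0=0$ and $\partial_t\Delta_t=W(\lambda_t-u)$, Gr\"onwall's lemma shows
that $\E\|\Delta_t\|^2\leq C\delta^2L^3$. Together with \eqref{eq:trial} and
Lemma~\ref{lem:multiplicative}, this proves the bound on $\Pi(\bar\lambda-u)$.

Where $\lambda_t>0$, we have $\log(\lambda_t/\zeta)=\log(u/\zeta)+tWu$, which is
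deterministic. Moreover $\E\lambda_t=u+\E r_t$, because $\E M_t=1$. Therefore
\[
\Cost(\lambda)=\int_0^1\Bigl\langle u+\E r_t,\ \log\frac u\zeta-1+tWu\Bigr\rangle\dd t .
\]
The function $u|\log(u/\zeta)|$ is bounded by $C$, so the contribution of $\E r_t$ is
at most $C\sup_t\E\|\Delta_t\|_{L^1}\leq C\delta L^3$. The remaining part is
$\F_\zeta(u)$ with $W$ in place of $W_0$, and this replacement costs at most
$C\eps L^3$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:free-energy}}

Take $\Phi=0$ in Lemma~\ref{lem:variational}. Applying
Proposition~\ref{prop:coercivity} to the optimal $1$-growth gives
$-\eps\log Z_\eps(\zeta)\geq\inf\F_\zeta-C\delta L^3$. Conversely, for any
$0\leq u\leq\zeta$, Proposition~\ref{prop:trial} gives
$-\eps\log Z_\eps(\zeta)\leq\F_\zeta(u)+C\delta L^3$. By \eqref{eq:truncation}, these
$u$ suffice to compute the infimum. \qed

\subsection{Proof of Corollary~\ref{cor:pressure}}

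It is enough to show that $\inf\F_z=-p(z)L^3$ for each constant $z$. Let
$0\leq u\leq z$ and $\varphi(a)=a\log(a/z)-a$. The operator $T$ is self-adjoint, and
it is an average of measure-preserving maps of $\Y$. The function
$\varphi(a)-a^2/(2z)$ is convex on $[0,z]$, so Jensen's inequality gives
\[
\int_\Y\varphi(u)\dd y\geq\int_\Y\varphi(Tu)\dd y
+\frac1{2z}\bigl(\|u\|^2-\|Tu\|^2\bigr).
\]
Adding $\frac12\langle u,W_0u\rangle=\frac12\langle Tu,BTu\rangle$, we obtain
\begin{equation}
\label{eq:local}
\F_z(u)\geq\int_\T\G_z\bigl(Tu(x,\cdot)\bigr)\dd x
+\frac1{2z}\bigl(\|u\|^2-\|Tu\|^2\bigr)\geq-p(z)L^3 .
\end{equation}
Equality holds for $u(x,\omega)=f(\omega)$ with $f\in\M_z$. \qed

\subsection{Proof of Theorem~\ref{thm:ldp}}

\proofstep{Step 1: Level sets}
Let $\F_\zeta(u_n)$ be bounded. Then the entropies are bounded, so $(u_n)$ is
uniformly integrable and, along a subsequence, converges weakly in $L^1$ to some $u$.
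The entropy is convex and weakly lower semicontinuous. Along a further subsequence,
$\min(u_n,m)$ converges weakly in $L^2$ to some $v_m$ for each integer $m$, and
$v_m\uparrow u$ by uniform integrability. The operator $W_0$ preserves positivity and
is compact by Lemma~\ref{lem:kernel}. Thus
\[
\liminf_n\langle u_n,W_0u_n\rangle\geq\langle v_m,W_0v_m\rangle
\uparrow\langle u,W_0u\rangle ,
\]
and $\F_\zeta$ has compact level sets.

\proofstep{Step 2: Laplace limit}
For a rate function with compact level sets, the large deviation principle follows
from the Laplace limit for bounded Lipschitz functions
\cite[Theorem~1.2.3 and Corollary~1.2.5]{DE}. We therefore only need to show, for
such $\Phi$, that
\begin{equation}
\label{eq:laplace}
\lim_{\eps\to0}\bigl(-\eps\log Z_\eps(\zeta,\Phi)\bigr)=\inf(\F_\zeta+\Phi).
\end{equation}
The test functions defining $d$ form a compact subset of $C(\Y)$. Applying
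Lemma~\ref{lem:additive} to a finite net shows that $\E\,d(\mu,\bar\lambda)\to0$,
uniformly over $A$-growths. Cells have diameter at most $C\delta$, so for
$0\leq u\leq A\zeta$,
\[
d(\bar\lambda,u)\leq C\delta L^3+L^{3/2}\|\Pi(\bar\lambda-u)\| .
\]
Hence $\E\,d(\mu,u)\to0$ both in Proposition~\ref{prop:coercivity} and in
Proposition~\ref{prop:trial}. The first of these, applied to the optimal growth of
Lemma~\ref{lem:variational}, gives the lower bound in \eqref{eq:laplace}. The second
bounds the upper limit by $\F_\zeta(u)+\Phi(u)$ whenever $u/\zeta$ is bounded. Any
$u$ with $\F_\zeta(u)<\infty$ is the $L^1$ limit of $\min(u,A\zeta)$, so
\eqref{eq:truncation} completes the proof. \qed

\section{Orientational order}
\label{sec:order}

This section proves Theorem~\ref{thm:order}. The two terms in \eqref{eq:local} play
different roles. The first places the density near $\M_z$ at most points. The second
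keeps it nearly constant along the rods, and a velocity averaging argument in the
spirit of \cite{GLPS} turns this into slow variation in all directions.

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Let $\lambda$ be the $1$-growth that generates the Gibbs measure, and let
$u=\Pi\bar\lambda$. We abbreviate $u(x,\cdot)$ to $u(x)$ and write
$[X]=L^{-3}\,\E\int_\T X(x)\dd x$. Expand
$u=\sum_k\hat u(k,\omega)e^{ik\cdot x}$ over $k\in(2\pi/L)\mathbb Z^3$.

\proofstep{Step 1: Excess free energy}
Lemma~\ref{lem:variational}, Proposition~\ref{prop:coercivity} and
Corollary~\ref{cor:pressure} give $\E\F_z(u)\leq(-p(z)+C\delta)L^3$. The operator $T$
multiplies $\hat u$ by $s_k(\omega)=\sinc(k\cdot\omega/2)$, where
$\sinc r=(\sin r)/r$. With $w_k(\omega)=\min(1,(k\cdot\omega)^2)$, we have
$w_k\leq C(1-s_k^2)$ and $(1-s_k)^2\leq Cw_k$. So \eqref{eq:local} implies
\begin{equation}
\label{eq:excess}
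\bigl[\G_z(Tu(x))+p(z)\bigr]\leq C\delta,\qquad
\E\sum_k\int_{\Sph}w_k|\hat u|^2\dd\omega\leq C\delta ,
\end{equation}
and in particular $\E\|u-Tu\|^2\leq C\delta L^3$.

The set $\{0\leq f\leq z\}$ is compact for $d$, and $\G_z$ is lower semicontinuous on
it. For each $\kappa>0$ there is therefore $C_\kappa$ such that
$\dist(f,\M_z)\leq\kappa+C_\kappa(\G_z(f)+p(z))$ on this set. Taking $f=Tu(x)$, we
find that $e(x):=\dist(u(x),\M_z)$ satisfies $[e]\to0$, uniformly in $L$.

\proofstep{Step 2: Velocity averaging}
For $k\neq0$, the variable $k\cdot\omega$ is uniform on $[-|k|,|k|]$. Hence
\[
\int_{\Sph}\frac{\dd\omega}{w_k+\delta}\leq1+\frac{\pi}{2|k|\sqrt\delta}.
\]
For $|a|\leq R$ we have $|e^{ik\cdot a}-1|^2\leq\min(4,2R|k|)$. By the
Cauchy--Schwarz inequality,
\[
|e^{ik\cdot a}-1|^2\Bigl(\int_{\Sph}|\hat u|\dd\omega\Bigr)^2
\leq\frac{CR}{\sqrt\delta}\int_{\Sph}(w_k+\delta)|\hat u|^2\dd\omega .
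\]
The kernel of $B$ is bounded by $2$, and $\sum_k\int|\hat u|^2\dd\omega\leq z^2$.
Summing over $k$ and using \eqref{eq:excess}, we get
\begin{equation}
\label{eq:averaging}
\bigl[\|Bu(x+a)-Bu(x)\|_{L^2(\Sph)}^2\bigr]\leq CR\sqrt\delta=CR\,\eps^{1/6}.
\end{equation}

\proofstep{Step 3: Slow variation}
The kernel of $B$ is also Lipschitz, so $\|Bf-Bg\|_{L^\infty}\leq2d(f,g)$. Choosing
$g\in\M_z$ and using \eqref{eq:EL} gives
$d(f,ze^{-Bf})\leq(1+2z)\dist(f,\M_z)$ for all $f\geq0$. It follows that
\[
d\bigl(u(x+a),u(x)\bigr)\leq(1+2z)\bigl(e(x+a)+e(x)\bigr)
+z\|Bu(x+a)-Bu(x)\|_{L^2(\Sph)} .
\]
Let $u_{x,R}$ be the average of $u(x')$ over $x'\in D_R(x)$. Averaging over
$|a|\leq R$ and using Step~1 and \eqref{eq:averaging}, we obtain
\[
\bigl[\dist(u_{x,R},\M_z)\bigr]\leq C[e]+C\bigl(R\,\eps^{1/6}\bigr)^{1/2}\to0 .
\]

\proofstep{Step 4: Return to the empirical measure}
Let $\phi$ be a function on $\Sph$ with $|\phi|\leq1$ and $\mathrm{Lip}\,\phi\leq1$.
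Set $\psi(x',\omega)=|D_R|^{-1}\one_{D_R(x)}(x')\,\phi(\omega)$. Since $R\geq1$, we
have $\|\psi\|\leq1$ and $\|(1-\Pi)\psi\|_{L^1}\leq C\delta$. Moreover,
\[
\int\phi\dd(\mu_{x,R}-u_{x,R})
=\langle\psi,\mu-\bar\lambda\rangle+\langle(1-\Pi)\psi,\bar\lambda\rangle .
\]
By Lemma~\ref{lem:additive}, the expected absolute value of this quantity is at most
$C(\sqrt\eps+\delta)$. Both measures have expected mass at most $z$, so a finite net
of functions $\phi$ gives $[d(\mu_{x,R},u_{x,R})]\to0$. Hence
$[\dist(\mu_{x,R},\M_z)]\to0$. The Gibbs measure is translation invariant, so this
average equals $\E[\dist(\mu_{0,R},\M_z)]$.
\end{proof}

\appendix

\section{The excluded-volume operator}
\label{app:kernel}

This appendix compares $W$ with $W_0$ in Fourier variables. The product form of the
limiting kernel is familiar in the physics of rods \cite{DSO}.

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
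\proofstep{Step 1: Geometry}
The rods $(x,\omega)$ and $(x',\omega')$ overlap exactly when $x-x'$ lies, modulo
$L\mathbb Z^3$, in the $\eps$-neighborhood $P_\eps$ of the parallelogram
$P=[-\frac12,\frac12]\omega+[-\frac12,\frac12]\omega'$. The set $P_\eps$ is contained
in the ball of radius $2$. By Steiner's formula,
\[
|P_\eps|=2\eps|\omega\times\omega'|+2\pi\eps^2+\tfrac43\pi\eps^3 .
\]
The mean of $|\omega\times\omega'|$ is $\pi/4$, so $W1\leq13$. Schur's test gives
$\|W\|\leq13$.

The set $P_\eps$ lies in a slab of width $2\eps$. It therefore meets a cube of side at
most $\delta$ in a volume at most $C\eps\delta^2$. For a cell $K=Q\times U$ this gives
$W\one_K\leq C\delta^2|U|\leq C|K|/\delta$. Since also
$\int_\Y W\one_K\leq13|K|$, we get $\|W\one_K\|^2\leq C|K|^2/\delta$.

\proofstep{Step 2: Comparison with $W_0$}
On the $k$th Fourier mode in $x$, the operators $W$ and $W_0$ act on $L^2(\Sph)$ with
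kernels
\[
\hat W(k)=\frac1\eps\int_{P_\eps}e^{-ik\cdot x}\dd x,\qquad
\hat W_0(k)=2|\omega\times\omega'|\,s_k(\omega)s_k(\omega'),
\]
where $s_k(\omega)=\sinc(k\cdot\omega/2)$. For $\omega\neq\pm\omega'$, let $n$ be a
unit normal to $P$. The prism $P+[-\eps,\eps]n$ is contained in $P_\eps$ and
contributes $\hat W_0(k)\sinc(\eps k\cdot n)$ to $\hat W(k)$. The rest of $P_\eps$ has
volume at most $11\eps^2$. Thus
\[
|\hat W(k)-\hat W_0(k)|\leq2\eps|k|\,|s_k(\omega)s_k(\omega')|+11\eps .
\]
Since $k\cdot\omega$ is uniform on $[-|k|,|k|]$, and both $\sinc$ and its derivative
are square integrable,
\begin{equation}
\label{eq:sinc}
\int_{\Sph}s_k^2\dd\omega\leq\min\Bigl(1,\frac\pi{|k|}\Bigr),\qquad
\int_{\Sph}|\nabla_\omega s_k|^2\dd\omega\leq C|k| .
\end{equation}
So the Hilbert--Schmidt norm of $\hat W(k)-\hat W_0(k)$ is at most $C\eps$ for every
$k$. This proves $\|W-W_0\|\leq C\eps$.

\proofstep{Step 3: Regularization}
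The function $|\omega\times\omega'|$ is Lipschitz. By \eqref{eq:sinc}, the kernels
$\hat W_0(k)$, $|k|\hat W_0(k)$ and $\nabla_\omega\hat W_0(k)$ have Hilbert--Schmidt
norms bounded independently of $k$. Hence $W_0$ is bounded from $L^2$ to $H^1$. Cells
are uniformly bi-Lipschitz images of cubes of side $\delta$, so Poincar\'e's inequality
gives $\|(1-\Pi)W_0\|\leq C\delta$. Taking adjoints gives
$\|W_0(1-\Pi)\|\leq C\delta$. The remaining estimates follow from these two and from
Step~2, because $\eps\leq\delta$.
\end{proof}

\section{Onsager's variational problem}
\label{app:onsager}

Here $B$ acts on functions on $\Sph$, brackets and norms refer to $L^2(\Sph)$, and
$\rho(f)=\int f\dd\omega$.

\begin{proof}[Proof of Proposition~\ref{prop:phase}]
\proofstep{Step 1: Minimizers}
Replacing $f$ by $\min(f,z)$ does not increase $\G_z$, so a minimizer exists by weak
compactness. A minimizer $f$ also minimizes the strictly convex functional obtained by
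linearizing the quadratic term at $f$. This gives \eqref{eq:EL}. Minimizers are thus
even, bounded by $z$ and Lipschitz, locally uniformly in $z$. In particular $\M_z$ is
compact in $C(\Sph)$, and uniform limits of minimizers for $z_n\to z$ belong to $\M_z$.
Inserting \eqref{eq:EL} into \eqref{eq:G} gives
\begin{equation}
\label{eq:virial}
p(z)=\rho(f)+\rho(f)^2S(f),\qquad f\in\M_z .
\end{equation}

\proofstep{Step 2: Spectrum of $B$}
By the Funk--Hecke formula, $B$ acts on spherical harmonics of degree $\ell$ as
multiplication by $b_\ell=\int_{-1}^1\sqrt{1-t^2}\,P_\ell(t)\dd t$, where $P_\ell$ is
the Legendre polynomial. One finds $b_0=\pi/2$ and $b_2=-\pi/16$. The Hilbert--Schmidt
norm gives $\sum_\ell(2\ell+1)b_\ell^2=8/3$, while $b_0^2+5b_2^2>2.66$. All other
eigenvalues therefore satisfy $b_\ell^2<0.007<b_2^2$, and
\begin{equation}
\label{eq:gap}
\langle g,Bg\rangle\geq-\frac\pi{16}\|g\|^2 .
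\end{equation}
Next, $\sqrt{1-t^2}=1-\sum_{n\geq1}c_nt^{2n}$ with $c_n>0$ summable. For $g$ of mean
zero,
\[
\langle g,Bg\rangle=-2\sum_{n\geq1}c_n\Bigl|\int\omega^{\otimes2n}g\dd\omega\Bigr|^2,
\]
which is negative if $g$ is even and nonzero. Hence $S(f)\leq\pi/4$ for $f\in\M_z$,
with equality only if $f$ is constant.

\proofstep{Step 3: Stability of the isotropic state}
Let $f\in\M_z$ and $g=f-\rho_z$. By \eqref{eq:EL}, $\log f-\log\rho_z+Bg=0$. Testing
against $g$ and using \eqref{eq:gap} gives
\[
0\geq\Bigl(\frac1{\max(\sup f,\rho_z)}-\frac\pi{16}\Bigr)\|g\|^2 .
\]
Put $z_*=16e^8/\pi$, so that $\rho_{z_*}=16/\pi$. We conclude that
\begin{equation}
\label{eq:separation}
z<z_*,\quad f\in\M_z,\quad f\neq\rho_z\qquad\Longrightarrow\qquad\sup f\geq16/\pi .
\end{equation}
In particular $\M_z=\{\rho_z\}$ for $z<16/\pi$. At $z=z_*$, take
$f=\rho_{z_*}(1+aP_2(\omega_3))$. The terms of order $a$ and $a^2$ vanish, and
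\[
\G_{z_*}(f)-\G_{z_*}(\rho_{z_*})
=-\frac{\rho_{z_*}a^3}6\int P_2(\omega_3)^3\dd\omega+O(a^4).
\]
The integral equals $2/35$, so $\rho_{z_*}\notin\M_{z_*}$.

\proofstep{Step 4: The transition}
The function $q(s)=p(e^s)$ is a supremum of affine functions, and $\rho(f)$ is a
subgradient at $s$ for each $f\in\M_{e^s}$. Let $r(q)$ be the positive root of
$r+\frac\pi4r^2=q$. By \eqref{eq:virial} and Step~2,
\begin{equation}
\label{eq:density}
\rho(f)\geq r(q(s)),\quad\text{with equality only if $f$ is constant.}
\end{equation}
Define $\Psi(q)=\log r(q)+\frac\pi2r(q)$, so that $\Psi'=1/r$. By \eqref{eq:density},
the function $J(s)=\Psi(q(s))-s$ is nondecreasing. The constant state has pressure
$\rho_z+\frac\pi4\rho_z^2$, at which $\Psi=\log z$. Hence $J\geq0$, and $J(\log z)=0$
exactly when $\rho_z\in\M_z$. By Step~3, there is $\zc\in[16/\pi,z_*)$ such that
$\rho_z\in\M_z$ exactly when $z\leq\zc$.

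For $s<\log\zc$, we have $J=0$ near $s$, so $q'(s)=r(q(s))$. Then \eqref{eq:density}
excludes nonconstant minimizers, which proves (a). For $z>\zc$ no minimizer is
constant, so $S_z<\pi/4$ by Step~2 and compactness.

Now let $z_n\downarrow\zc$ and $f_n\in\M_{z_n}$. A subsequence converges uniformly to
some $f\in\M_{\zc}$. By \eqref{eq:separation}, $\sup f\geq16/\pi>\rho_{\zc}$, so $f$ is
not constant. Therefore
$\rho_{\mathrm N}\geq\rho(f)>r(p(\zc))=\rho_{\mathrm I}$, which proves (c).

\proofstep{Step 5: Large activity}
Let $f\in\M_z$ and $\rho=\rho(f)$. From \eqref{eq:EL} we get $\rho\geq ze^{-2\rho}$, so
$\rho\to\infty$ as $z\to\infty$. The probability density $f/\rho$ minimizes
$\int g\log g\dd\omega+\rho S(g)$, whose first term is nonnegative. Comparison with the
uniform law on a cap of radius $1/\rho$ gives $\rho S(f)\leq2\log\rho+C$. Thus
$S_z\to0$, which completes (b).
\end{proof}

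\end{document}
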